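\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\dtv}{\partial_t^\bullet}
\DeclareMathOperator{\Tr}{Tr}
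\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title{Oldroyd-B drops and jets do not break up in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the free boundary problem for an incompressible Oldroyd-B liquid with surface tension in three space dimensions. Inertia is included, and no symmetry, slenderness or smallness is assumed. We prove that a classical solution cannot break up in finite time. More precisely, the liquid domain satisfies a Poincar\'e inequality whose constant grows at most like $e^{t/(2\lambda)}$, where $\lambda$ is the relaxation time. This excludes pinch-off at points and along curves.

Moreover, for periodic jets we show that the energy in excess of one spherical drop per period cannot decay faster than $e^{-t/(3\lambda)}$. The exponent and the prefactor of this bound are those of the elasto-capillary thinning law known from formal asymptotics.

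Finally, we prove that the one-dimensional slender jet model with inertia has a unique global strong solution with positive radius for all $H^1$ data.
\end{abstract}

\section{Introduction}

A Newtonian thread that thins under surface tension is observed to break in finite time, and the event is described by a self-similar singularity \cite{Eggers}. A small amount of dissolved polymer changes this. The liquid collects in beads, which stay joined by long thin threads \cite{Goldin}. The standard description of such a liquid is the Oldroyd-B model. Formal asymptotics and simulations predict that its threads thin like $e^{-t/(3\lambda)}$ and never break \cite{Bousfield,EntovHinch,Clasen,EHS}.

Proofs have been restricted to reduced models. Renardy \cite{Renardy} excluded break-up for a one-dimensional slender jet approximation without inertia; see also Fontelos \cite{Fontelos} for a family of one-dimensional models. We know of no proof that includes inertia, and of none for the three-dimensional equations, even under axial symmetry. For free surface flows of Oldroyd type, local smooth solutions are known for a fluid layer \cite{LeMeur}, and self-contact of the surface can occur in finite time in two dimensions \cite{DMS}. Global regularity for large data is not available even in a fixed domain, see the discussions in \cite{BBM,BLW}. General criteria against the collapse of material tubes \cite{CF} require bounds on the velocity that are not known here.

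The goal of this work is to exclude break-up for the following system.

\subsubsection*{Problem $(\mathbf P)$:}
Find a moving domain $\Omega_t$, a velocity $\bv$, a pressure $p$ and a symmetric tensor field $\B$ such that
\begin{subequations}\label{P}
\begin{align}
\varrho\,\dtv\bv&=\Div\T,\qquad \Div\bv=0 &&\text{in }\Omega_t,\label{Pv}\\
\dtv\B+\tfrac1\lambda(\B-\I)&=\nabla\bv\,\B+\B(\nabla\bv)^T &&\text{in }\Omega_t,\label{PB}\\
\T\bn&=-\gamma\varkappa\,\bn,\qquad \mathcal V=\bv\cdot\bn &&\text{on }\partial\Omega_t,\label{Pbc}
\end{align}
\end{subequations}
where $\dtv=\partial_t+\bv\cdot\nabla$ and
\[
\T=-p\I+2\eta\D+G(\B-\I),\qquad \D=\tfrac12\big(\nabla\bv+(\nabla\bv)^T\big).
\]
Here $\bn$ is the outer unit normal, $\mathcal V$ is the normal velocity of $\partial\Omega_t$, and $\varkappa$ is the sum of the principal curvatures, which is positive for a ball. The constants $\varrho,\eta,\gamma\ge0$ are the density, the solvent viscosity and the surface tension. The constants $G,\lambda>0$ are the elastic modulus and the relaxation time. The domain is a subset of $\R^3$ (a \emph{drop}) or of $\R^2\times(\R/L\Z)$ (a \emph{periodic jet}).

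A related treatment of viscoelasticity appears in the tumour growth model of Garcke, Kov\'acs and Trautwein \cite{GKT}. Following \cite{MP}, they split the deformation gradient as $\F=\F_e\F_d$ and regard $\B=\F_e\F_e^T$ as its elastic part. They add the free energy $\Tr(\B-\ln\B)$, see \cite{HL,BB}, to an interfacial energy, and they use the sum to construct solutions of a phase field model. We use the same kind of energy to control the geometry of a sharp interface. In their notation, the energy bounds $\F_e$ in $L^2$, and relaxation lets $\F_d$ grow at most like $e^{t/(2\lambda)}$. Hence the flow map stays bounded in $H^1$. A volume preserving map with this bound cannot pull a material cross-section through an arbitrarily small neck.

Several other ideas have earlier sources. Lemma \ref{lem:split} is a form of Lodge's integral representation of the stress \cite{Lodge}. Poincar\'e inequalities are transferred by changes of variables in \cite{GG}. The transported flux in Section \ref{sec:jet} is suggested by the analogy with magnetohydrodynamics \cite{OP}, and one-sided energy bounds for pattern formation go back to \cite{KO}. Section \ref{sec:1d} uses the pointwise argument of Andrews \cite{Andrews} and the effective velocity of Kanel' \cite{Kanel} and of Bresch and Desjardins \cite{BD}, which was applied to Newtonian jets in \cite{CDNP}.

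The paper is organised as follows. Section \ref{sec:model} contains the splitting of the deformation and the energy identity. In Section \ref{sec:drop} we exclude break-up of drops. Section \ref{sec:jet} treats periodic jets and the thinning law. These results hold for every classical solution on its whole interval of existence. They do not assert that this interval is infinite. In Section \ref{sec:1d} we prove global existence for the slender jet model with inertia.

\subsection{Notation}
Vectors are set in bold and matrices in blackboard bold. Inequalities between symmetric matrices are meant in the sense of quadratic forms. We write $|\Omega|$ for volume and $|\partial\Omega|$ for area, both per period in the case of a jet. The cross-section of $\Omega_t$ at height $z$ and its area are
\[
\Sigma_z(t)=\Omega_t\cap\{x_3=z\},\qquad A(t,z)=\mathcal H^2(\Sigma_z(t)).
\]
For $y>0$ and positive definite $\B$ we put
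\[
\varphi(y)=y-\ln y-1,\qquad \varphi_+(y)=\varphi(\max\{y,1\}),\qquad W(\B)=\Tr(\B-\ln\B-\I).
\]
Both $\varphi$ and $\varphi_+$ are convex and non-negative, and $\varphi_+\le\varphi$ is non-decreasing. Maximising $y-2\varphi(y)$ gives
\begin{equation}\label{eq:phi}
y\le2\varphi(y)+2 .
\end{equation}

\section{Modelling aspects}\label{sec:model}

By a \emph{classical solution} of $(\mathbf P)$ on $[0,T)$, $T\in(0,\infty]$, we mean the following. There is a flow map $\bX\in C^1([0,T);C^2(\overline{\Omega_0}))$ with $\bX(0)=\mathrm{id}$ and $\partial_t\bX=\bv\circ\bX$, and each $\bX(t)$ is a diffeomorphism of $\overline{\Omega_0}$ onto $\overline{\Omega_t}$. The fields $\bv,\B,\T$ are of class $C^1$ up to the boundary, and \eqref{P} holds pointwise. No bound is assumed as $t\to T$. Throughout, $\Omega_0$ is bounded with $C^2$ boundary, and $\B_0=\B(0)$ is positive definite on $\overline{\Omega_0}$.

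\subsection{Elastic and dissipative parts of the deformation}
The deformation gradient $\F=\nabla\bX$ satisfies $\partial_t\F=(\nabla\bv\circ\bX)\F$ and $\det\F=1$. If $\F=\F_e\F_d$ and $\B\circ\bX=\F_e\F_e^T$, then
\[
\C:=\F^{-1}(\B\circ\bX)\F^{-T}=\F_d^{-1}\F_d^{-T}.
\]
A lower bound on $\C$ is therefore an upper bound on the dissipative part $\F_d$.

\begin{lemma}\label{lem:split}
For a classical solution and all $t\in[0,T)$,
\begin{equation}\label{eq:split}
\F\,\B_0\,\F^T\le e^{t/\lambda}\,\B\circ\bX\qquad\text{in }\Omega_0 .
\end{equation}
In particular, $\B$ is positive definite.
\end{lemma}

\begin{proof}
By \eqref{PB}, $\lambda\partial_t\C=\F^{-1}\F^{-T}-\C\ge-\C$. Hence $e^{t/\lambda}\C$ is non-decreasing, and $\C(0)=\B_0$.
\end{proof}

\subsection{The energy identity}
We define
\[
E(t)=\int_{\Omega_t}\Big(\frac\varrho2|\bv|^2+\frac G2W(\B)\Big)\dd x+\gamma|\partial\Omega_t|,
\qquad K=\frac{4E(0)}G+6|\Omega_0| .
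\]

\begin{lemma}\label{lem:energy}
For a classical solution,
\begin{equation}\label{eq:energy}
\ddt E+\int_{\Omega_t}\Big(2\eta|\D|^2+\frac G{2\lambda}\Tr(\B+\B^{-1}-2\I)\Big)\dd x=0,
\qquad \int_{\Omega_t}\Tr\B\dd x\le K .
\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{Pv} with $\bv$ and use \eqref{Pbc} and the first variation of area. This gives
\[
\ddt\Big(\int_{\Omega_t}\frac\varrho2|\bv|^2\dd x+\gamma|\partial\Omega_t|\Big)
=-\int_{\Omega_t}\big(2\eta|\D|^2+G(\B-\I):\nabla\bv\big)\dd x .
\]
Multiplying \eqref{PB} by $\I-\B^{-1}$ gives
\[
\dtv W(\B)=2(\B-\I):\nabla\bv-\lambda^{-1}\Tr(\B+\B^{-1}-2\I).
\]
The identity follows by addition. Thus $E$ is non-increasing. The bound on $\Tr\B$ follows from \eqref{eq:phi}, applied to the three eigenvalues.
\end{proof}

\section{Drops}\label{sec:drop}

\subsection{Assumptions and absence of break-up}

\begin{assumptions}~
\begin{itemize}
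\item[(A1)] The constants satisfy $\varrho,\eta,\gamma\ge0$ and $G,\lambda>0$.
\item[(A2)] The set $\Omega_0\subset\R^3$ is bounded and connected with $C^2$ boundary, and $\B_0\ge b_{\min}\I$ for some $b_{\min}>0$.
\end{itemize}
\end{assumptions}

Under (A2) there is a constant $C_S=C_S(\Omega_0)$ with
\begin{equation}\label{eq:SP}
\inf_{c\in\R}\|f-c\|_{L^{3/2}(\Omega_0)}\le C_S\|\nabla f\|_{L^1(\Omega_0)}\qquad\forall\,f\in W^{1,1}(\Omega_0).
\end{equation}
This is the Sobolev--Poincar\'e inequality. We measure how well the liquid is connected by the smallest conductance between two of its portions.

\begin{definition}[Break-up]\label{def:break}
For $m>0$ let
\[
\mathcal C_m(t)=\inf\Big\{\int_{\Omega_t}|\nabla f|^2\dd x\ :\ f\in H^1(\Omega_t),\ |\{f\le0\}|\ge m,\ |\{f\ge1\}|\ge m\Big\}.
\]
A classical solution on $[0,T)$ with $T<\infty$ \emph{breaks up} if $\liminf_{t\to T}\mathcal C_m(t)=0$ for some $m>0$.
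\end{definition}

This notion includes the usual geometric scenarios. To state them, let $N$ be compact and let $O\supset N$ be open. We call $(N,O)$ an \emph{$m$-neck} of $\Omega_t$ if $\Omega_t\setminus N$ is the union of two disjoint open sets, each of which has volume at least $m$ outside $O$. The proof of Corollary \ref{cor:neck} shows that $\mathcal C_m\to0$ whenever an $m$-neck shrinks to a point or to a curve of bounded length.

\begin{theorem}[Absence of break-up]\label{thm:drop}
Let {\rm(A1)--(A2)} hold, and consider a classical solution of $(\mathbf P)$ on $[0,T)$. Then, for all $t\in[0,T)$,
\begin{equation}\label{eq:poincare}
\inf_{c\in\R}\|f-c\|_{L^{3/2}(\Omega_t)}\le C_S\Big(\frac K{b_{\min}}\Big)^{1/2}e^{t/(2\lambda)}\,\|\nabla f\|_{L^2(\Omega_t)}
\qquad\forall\,f\in H^1(\Omega_t),
\end{equation}
and, for all $m>0$,
\begin{equation}\label{eq:cond}
\mathcal C_m(t)\ge c_m(t):=\frac{b_{\min}\,m^{4/3}}{4C_S^2K}\,e^{-t/\lambda}.
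\end{equation}
In particular, the solution does not break up in finite time.
\end{theorem}

\begin{corollary}\label{cor:neck}
In the situation of Theorem \ref{thm:drop} the following holds.
\begin{enumerate}[\rm(i)]
\item If $(\overline{B_r(x_0)},B_{2r}(x_0))$ is an $m$-neck of $\Omega_t$, then $r\ge c_m(t)/(8\pi)$.
\item Let $\Gamma$ be a curve of length $\ell$, and let $r\le\frac12$. If $(\{\dist(\cdot,\Gamma)\le r\},\{\dist(\cdot,\Gamma)<\sqrt r\})$ is an $m$-neck of $\Omega_t$, then $\ln(1/r)\le C(1+\ell)/c_m(t)$ with an absolute constant $C$.
\item If $z_1<z_2$ and $\Omega_t$ has volume at least $m$ in each of $\{x_3<z_1\}$ and $\{x_3>z_2\}$, then $\int_{z_1}^{z_2}A(t,z)^{-1}\dd z\le1/c_m(t)$.
\item Let $T<\infty$, and let $\Omega_*$ be the $L^1$ limit of $\Omega_{t_n}$ for some $t_n\to T$. Then $\Omega_*$ is not, up to a null set, a union $S_0\cup S_1$ of bounded sets of positive volume such that $\overline{S_0}\cap\overline{S_1}$ has zero Newtonian capacity.
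\end{enumerate}
\end{corollary}

\begin{remark}~
\begin{enumerate}[\rm(i)]
\item The bounds do not involve $\eta$. They hold for the upper convected Maxwell liquid ($\eta=0$) and for creeping flow ($\varrho=0$).
\item The proof uses only incompressibility, \eqref{eq:split} and a bound on $\int\Tr\B$. It therefore also applies to a drop immersed in a Newtonian fluid, as long as the total energy is non-increasing.
\item Singularities that leave the liquid connected are not excluded. Examples are self-contact of the surface, blow-up of the stress at a point, and the formation of a pinhole in a film.
\end{enumerate}
\end{remark}

\subsection{Proof of the estimates}

\begin{proof}[Proof of Theorem \ref{thm:drop}]
Let $f\in H^1(\Omega_t)$ and $\tilde f=f\circ\bX(t)$. Then $\nabla\tilde f=\F^T(\nabla f\circ\bX)$, and \eqref{eq:split} yields
\[
b_{\min}|\nabla\tilde f|^2\le e^{t/\lambda}\big(\nabla f\cdot\B\nabla f\big)\circ\bX\le e^{t/\lambda}\big(\Tr\B\,|\nabla f|^2\big)\circ\bX .
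\]
We take square roots and integrate. Since $\det\F=1$, the Cauchy--Schwarz inequality and \eqref{eq:energy} give
\[
\|\nabla\tilde f\|_{L^1(\Omega_0)}\le\big(Ke^{t/\lambda}/b_{\min}\big)^{1/2}\|\nabla f\|_{L^2(\Omega_t)} .
\]
Also $\|\tilde f-c\|_{L^{3/2}(\Omega_0)}=\|f-c\|_{L^{3/2}(\Omega_t)}$. Hence \eqref{eq:poincare} follows from \eqref{eq:SP}.

Now let $f$ be admissible in the definition of $\mathcal C_m(t)$. For every $c$ we have $|f-c|\ge\frac12$ on one of the sets $\{f\le0\}$ and $\{f\ge1\}$. So the left-hand side of \eqref{eq:poincare} is at least $\frac12m^{2/3}$, which proves \eqref{eq:cond}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:neck}]
Let $(N,O)$ be an $m$-neck, with $\Omega_t\setminus N=U_0\cup U_1$. Let $\psi$ be Lipschitz with $\psi=1$ on $N$ and $\psi=0$ outside $O$. The boundary of $U_1$ relative to $\Omega_t$ lies in $N$. Hence $f=(1-\psi)\mathbf 1_{U_1}$ is locally Lipschitz in $\Omega_t$, with $|\nabla f|\le|\nabla\psi|$ almost everywhere. It is admissible for $\mathcal C_m(t)$, and so
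\begin{equation}\label{eq:cap}
c_m(t)\le\mathcal C_m(t)\le\int_{\R^3}|\nabla\psi|^2\dd x .
\end{equation}

For (i) we take $\psi=2r/|x-x_0|-1$ on $O\setminus N$. The integral in \eqref{eq:cap} then equals $8\pi r$.

For (ii) we put $d=\dist(\cdot,\Gamma)$ and take $\psi=2\ln(\sqrt r/d)/\ln(1/r)$ on $O\setminus N$. We have $|\{d\le\rho\}|\le C(1+\ell)\rho^2$ for $\rho\le1$. Summing over dyadic shells bounds the integral in \eqref{eq:cap} by $C(1+\ell)/\ln(1/r)$.

For (iii) let $\delta>0$ and $R_\delta=\int_{z_1}^{z_2}(A+\delta)^{-1}\dd z$. Let $f=f(x_3)$ vanish below $z_1$, equal $1$ above $z_2$, and satisfy $f'=R_\delta^{-1}(A+\delta)^{-1}$ in between. Then $c_m(t)\le\int Af'^2\dd z\le1/R_\delta$, and we let $\delta\to0$.

For (iv) suppose that such $S_0,S_1$ exist, and let $m=\frac13\min\{|S_0|,|S_1|\}$. Zero capacity provides $\psi\in C_c^\infty(\R^3)$ with the following properties: it equals $1$ on an open neighbourhood $U$ of $\overline{S_0}\cap\overline{S_1}$, its support has volume less than $m$, and $\int|\nabla\psi|^2<c_m(T)$. The compact sets $\overline{S_0}\setminus U$ and $\overline{S_1}\setminus U$ are disjoint. Choose $\chi\in C_c^\infty(\R^3)$ equal to $0$ near the first and to $1$ near the second, with $0\le\chi\le1$, and put $f=(1-\psi)\chi$. Then $|\nabla f|\le|\nabla\psi|$ almost everywhere in $\Omega_*$. For large $n$, the function $f$ is admissible for $\mathcal C_m(t_n)$. Therefore
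\[
c_m(T)\le\lim_{n\to\infty}\int_{\Omega_{t_n}}|\nabla f|^2\dd x=\int_{\Omega_*}|\nabla f|^2\dd x<c_m(T),
\]
which is a contradiction.
\end{proof}

\section{Periodic jets}\label{sec:jet}

\subsection{Assumptions and the thinning law}
In this section $\Omega_t\subset\R^2\times(\R/L\Z)$. We define $R>0$ by $|\Omega_0|=\frac43\pi R^3$.

\begin{assumptions}~
\begin{itemize}
\item[(A3)] There is a field $\bJ_0\in C^1(\overline{\Omega_0};\R^3)$ with $\Div\bJ_0=0$, $\bJ_0\cdot\bn=0$ on $\partial\Omega_0$, $\bJ_0\otimes\bJ_0\le\B_0$, and
\[
\Phi:=\frac1L\int_{\Omega_0}\bJ_0\cdot\be_3\dd x>0 .
\]
\item[(A4)] $\gamma>0$ and $L>3R$.
\end{itemize}
\end{assumptions}

Assumption (A3) expresses that the initial jet is unbroken. For a smooth profile $\Omega_0=\{|x'|<h_0(x_3)\}$, $x'=(x_1,x_2)$, with $\B_0=\I$, we may take
\[
\bJ_0=\frac{\Phi}{\pi h_0^2}\Big(\frac{h_0'}{h_0}x',1\Big),\qquad \Phi=\pi\min\frac{h_0^2}{\sqrt{1+h_0'^2}} .
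\]
Assumption (A4) holds in the Rayleigh--Plateau unstable range $L>2\pi a$, where $\pi a^2L=|\Omega_0|$.

We define the excess energy, the harmonic mean radius and the elasto-capillary radius by
\begin{equation}\label{eq:eps}
\mathcal E(t)=E(t)-4\pi\gamma R^2,\qquad
\frac L{\pi\bar h(t)^2}=\int_0^L\frac{\mathrm dz}{A(t,z)},\qquad
\epsilon(t)=\Big(\frac{G\Phi^2}{2\pi^2\gamma}\Big)^{1/3}e^{-t/(3\lambda)} .
\end{equation}

\begin{theorem}[Thinning of jets]\label{thm:jet}
Let {\rm(A1)} and {\rm(A3)} hold, and consider a classical solution of $(\mathbf P)$ on $[0,T)$.
\begin{enumerate}[\rm(i)]
\item For all $t<T$ we have $\int_0^LA(t,z)^{-1}\dd z\le K\Phi^{-2}e^{t/\lambda}$. If some cross-section $\Sigma_{z_0}(t)$ is contained in an open disc of radius $r$, then
\[
\frac1r\le\frac2L+\frac{\pi K}{\Phi^2}\,e^{t/\lambda}.
\]
\item Let also {\rm(A4)} hold. For every $\delta\in(0,1)$ there is $t_\delta$, depending only on $\delta,G,\gamma,\lambda,\Phi,L,R$, such that for $t_\delta\le t<T$
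\begin{align}
\mathcal E(t)&\ge(1-\delta)\,3\pi\gamma\,(L-2R)\,\epsilon(t),\label{eq:rate}\\
\bar h(t)^2\,\mathcal E(t)&\ge\frac{G\Phi^2L}{9\pi}\,e^{-t/\lambda}.\label{eq:radius}
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}~
\begin{enumerate}[\rm(i)]
\item For a relaxed, nearly cylindrical jet of radius $a$ we have $\Phi\approx\pi a^2$ and $\epsilon(t)\approx(Ga^4/(2\gamma))^{1/3}e^{-t/(3\lambda)}$. This is the thread radius predicted in \cite{EntovHinch}, with the prefactor of \cite{Clasen}. A ball of radius $R$ joined to a uniformly stretched thread of radius $\epsilon$ and length $L-2R$ has, to leading order, the excess energy $3\pi\gamma(L-2R)\epsilon$. So \eqref{eq:rate} agrees with the predicted beads-on-a-string state, including the constant. We do not prove a matching upper bound.
\item By \eqref{eq:radius}, $\bar h(t)\ge c\,\Lambda^{-1/3}e^{-t/(3\lambda)}$ at all large times at which $\mathcal E(t)\le\Lambda\bar h(t)$. The estimates in part (ii) are informative when the jet approaches one drop per period. If several drops persist, then $\mathcal E$ stays bounded away from zero.
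\end{enumerate}
\end{remark}

\subsection{A transported flux}

\begin{lemma}\label{lem:flux}
Define $\bJ$ on $\Omega_t$ by $\bJ\circ\bX=\F\bJ_0$. Then $\bJ\otimes\bJ\le e^{t/\lambda}\B$, and $\int_{\Omega_t}\bJ\cdot\nabla f\dd x=0$ for all periodic $f\in H^1(\Omega_t)$. For almost every $z$ we have $A(t,z)>0$ and
\begin{equation}\label{eq:flux}
\int_{\Sigma_z(t)}J_3\dd x'=\Phi,\qquad
\int_{\Sigma_z(t)}B_{33}\dd x'\ge\frac{e^{-t/\lambda}\Phi^2}{A(t,z)} .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:split} and (A3). Next,
\[
\int_{\Omega_t}\bJ\cdot\nabla f\dd x=\int_{\Omega_0}\bJ_0\cdot\nabla(f\circ\bX)\dd x=0 .
\]
Taking $f=f(x_3)$ shows that $\int_{\Sigma_z}J_3$ is almost everywhere constant in $z$. The displacement $X_3-x_3$ is periodic, so
\[
\int_{\Omega_t}J_3\dd x=\int_{\Omega_0}\bJ_0\cdot\nabla X_3\dd x=\int_{\Omega_0}\bJ_0\cdot\be_3\dd x=L\Phi .
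\]
The constant is therefore $\Phi$. The last inequality follows from $J_3^2\le e^{t/\lambda}B_{33}$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{An isoperimetric inequality}
The next lemma bounds the area of a periodic profile together with a penalty $g$ for its thin parts. The proof is a calibration by the first integral of the Delaunay surfaces.

\begin{lemma}\label{lem:iso}
Let $L>3R$ and $\delta\in(0,1)$. There is $k_*>0$ with the following property. Let $h>0$ be an $L$-periodic $C^1$ function with $\int_0^Lh^2\dd z=\frac43R^3$, and let $g\ge0$ be integrable. If $h+\frac12g\ge k_0$ almost everywhere for some $k_0\in(0,k_*]$, then
\begin{equation}\label{eq:iso}
\mathcal F:=\int_0^L\Big(2h\sqrt{1+h'^2}+g\Big)\dd z\ge4R^2+2(1-\delta)(L-2R)\,k_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $H=\max h$. We take $k_*<(4R^3/(3L))^{1/2}$, so that $k_0<H$. Put
\[
k=\max\{k_0,\min h\}\le H,\qquad S=H+k,\qquad q(y)=\frac2S(y^2+kH).
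\]
Then $q(k)=2k$ and $4y^2-q(y)^2=4S^{-2}(y^2-k^2)(H^2-y^2)$. Where $h\ge k$, the Cauchy--Schwarz inequality gives
\[
2h\sqrt{1+h'^2}\ge q(h)+\sqrt{4h^2-q(h)^2}\,|h'| .
\]
Where $h<k$ we have $k=k_0$, and so $2h+g\ge2k\ge q(h)$. The function $h$ takes every value in $(k,H)$ at least twice per period. Hence
\begin{equation}\label{eq:calib}
\mathcal F\ge\frac1S\Big(\frac83R^3+2kHL+4Q\Big),\qquad Q=\int_k^H\sqrt{(y^2-k^2)(H^2-y^2)}\dd y .
\end{equation}

We first derive a global bound. With $y=k+(H-k)\xi$, the Cauchy--Schwarz inequality gives
\[
\sqrt{(y+k)(y+H)}\ge2k+(H-k)\sqrt{\xi(1+\xi)} .
\]
Since $\int_0^1\sqrt{\xi(1-\xi)}\dd\xi=\frac\pi8$ and $\int_0^1\xi\sqrt{1-\xi^2}\dd\xi=\frac13$, we obtain
\[
Q\ge(H-k)^2\Big(\frac\pi4k+\frac{H-k}3\Big)\ge\frac13(H-k)^2S .
\]
With $\vartheta=4kH/S^2\in(0,1]$, inequality \eqref{eq:calib} becomes
\begin{equation}\label{eq:global}
\mathcal F\ge(1-\vartheta)f_1(S)+\vartheta f_2(S),\qquad
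f_1(S)=\frac{8R^3}{3S}+\frac43S^2,\quad f_2(S)=\frac{8R^3}{3S}+\frac{LS}2 .
\end{equation}
Here $f_1\ge4R^2$, with equality only at $S=R$, and $f_1\to\infty$ at $0$ and at $\infty$. Moreover $f_2\ge4R^2\sqrt{L/(3R)}>4R^2$.

Suppose now that the lemma fails. Then \eqref{eq:iso} is violated along a sequence with $k_0\to0$. By \eqref{eq:global}, $\vartheta\to0$ and $S\to R$ along this sequence. Since $\vartheta\ge2k/S$, it follows that $k\to0$ and $H\to R$. Using $\sqrt{y^2-k^2}\ge y-k^2/y$, we find
\[
Q\ge\frac13H^3-k^2H\Big(\frac12+\ln\frac Hk\Big)\ge\frac13S^3-S^2k-o(k).
\]
Then \eqref{eq:calib} gives
\[
\mathcal F\ge f_1(S)+\Big(\frac{2HL}S-4S\Big)k-o(k)\ge4R^2+\big(2(L-2R)-o(1)\big)k .
\]
As $k\ge k_0$, this is a contradiction.
\end{proof}

\begin{corollary}\label{cor:iso}
Let $L,R,\delta,k_*$ be as in Lemma \ref{lem:iso}. Let $\Omega$ be a bounded periodic $C^2$ domain of volume $\frac43\pi R^3$ whose cross-sections have area $A=\pi h^2>0$ for almost every $z$. Then $|\partial\Omega|\ge4\pi R^2$. If $g\ge0$ is integrable and $h+\frac12g\ge k_0$ almost everywhere for some $k_0\in(0,k_*]$, then
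\[
\frac1\pi|\partial\Omega|+\int_0^Lg\dd z\ge4R^2+2(1-\delta)(L-2R)\,k_0 .
\]
\end{corollary}

\begin{proof}
Write $\bn=(\bn',n_3)$. Let $\alpha\ge0$ and $\beta$ be smooth periodic functions of $z$ with $\alpha^2+\beta^2\le1$. The planar isoperimetric inequality, the coarea formula on $\partial\Omega$ and the divergence theorem give
\[
\int_0^L(2\pi h\alpha-A\beta')\dd z\le\int_{\partial\Omega}(\alpha|\bn'|-\beta n_3)\dd\mathcal H^2\le|\partial\Omega| .
\]
Let the subscript $\nu$ denote mollification in $z$ with a non-negative even kernel. We apply this inequality to $(\alpha_\nu,\beta_\nu)$ and take the supremum over $(\alpha,\beta)$. The result is
\[
\int_0^L\sqrt{4\pi^2h_\nu^2+(A_\nu')^2}\dd z\le|\partial\Omega| .
\]
The function $\hat h=(A_\nu/\pi)^{1/2}$ is smooth and positive, and $\int\hat h^2=\frac43R^3$. By Jensen's inequality $\hat h\ge h_\nu$, so that $\hat h+\frac12g_\nu\ge k_0$. Both $\hat h$ and $h_\nu$ tend to $h$ in $L^1$ as $\nu\to0$. Therefore
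\[
\int_0^L2\hat h\sqrt{1+\hat h'^2}\dd z=\frac1\pi\int_0^L\sqrt{4\pi^2\hat h^2+(A_\nu')^2}\dd z\le\frac1\pi|\partial\Omega|+o(1).
\]
The second claim follows from Lemma \ref{lem:iso} for $(\hat h,g_\nu)$. The first follows from the same lemma with $g=0$ and $k_0=\min\{k_*,\min\hat h\}$.
\end{proof}

\subsection{Proof of the thinning law}

\begin{proof}[Proof of Theorem \ref{thm:jet}]
The first bound in (i) follows by integrating \eqref{eq:flux} in $z$ and using \eqref{eq:energy}.

For the second we may assume $r<L/2$. Let $x_0$ be the centre of the disc, and work in the cell $|x_3-z_0|<L/2$. Define $\psi(\rho)=(r^{-1}-\rho^{-1})/(r^{-1}-2/L)$ on $[r,L/2]$, extended by $0$ to the left and by $1$ to the right. Put
\[
\zeta(x)=\tfrac12\operatorname{sign}(x_3-z_0)\,\psi(|x-x_0|).
\]
Then $\zeta$ vanishes near $\Sigma_{z_0}(t)$, and $\zeta-(x_3-z_0)/L$ is a periodic function in $H^1(\Omega_t)$. Lemma \ref{lem:flux} and \eqref{eq:energy} give
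\[
\Phi^2=\Big(\int_{\Omega_t}\bJ\cdot\nabla\zeta\dd x\Big)^2\le Ke^{t/\lambda}\int_{\Omega_t}|\nabla\zeta|^2\dd x\le\frac{\pi Ke^{t/\lambda}}{r^{-1}-2/L}.
\]
This proves (i).

We turn to (ii), and write $A=\pi h^2$ and $\epsilon=\epsilon(t)$. The entry $B_{33}$ is a convex combination of the eigenvalues of $\B$, so $W(\B)\ge\varphi_+(B_{33})$. By Jensen's inequality and \eqref{eq:flux},
\[
\int_{\Sigma_z}W(\B)\dd x'\ge A\,\varphi_+(y),\qquad y:=\frac{e^{-t/\lambda}\Phi^2}{A^2}=\frac{2\gamma\epsilon^3}{Gh^4}.
\]
Consequently,
\begin{equation}\label{eq:Elower}
E(t)\ge\gamma|\partial\Omega_t|+\pi\gamma\int_0^Lg\dd z,\qquad
g:=\frac{G}{2\pi\gamma}A\,\varphi_+(y)=\frac{\epsilon^3}{h^2}\,\frac{\varphi_+(y)}y .
\end{equation}
Let $y_*=32\gamma/(81G\epsilon)$ and $\theta=\varphi_+(y_*)/y_*\in[0,1)$. Then $\theta\to1$ as $t\to\infty$. Where $h\le\frac32\epsilon$ we have $y\ge y_*$. Since $\varphi_+(y)/y$ is non-decreasing, we get there
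\[
2h+g\ge\theta\Big(2h+\frac{\epsilon^3}{h^2}\Big)\ge3\theta\epsilon .
\]
Where $h>\frac32\epsilon$, the bound $2h+g\ge3\theta\epsilon$ is obvious. For large $t$ we apply Corollary \ref{cor:iso} with $k_0=\frac32\theta\epsilon$ and with $\delta/2$ in place of $\delta$. Together with \eqref{eq:Elower}, this gives \eqref{eq:rate}.

Finally, $|\partial\Omega_t|\ge4\pi R^2$ and \eqref{eq:Elower} imply $\int A\varphi_+(y)\dd z\le2\mathcal E/G$. Where $y\ge4$ we have $y\le4\varphi_+(y)$ by \eqref{eq:phi}. Where $y<4$ we have $Ay=\sqrt y\,\Phi e^{-t/(2\lambda)}\le2\Phi e^{-t/(2\lambda)}$. Hence
\[
\frac{e^{-t/\lambda}\Phi^2L}{\pi\bar h^2}=\int_0^LAy\dd z\le\frac8G\mathcal E+2L\Phi e^{-t/(2\lambda)} .
\]
By \eqref{eq:rate}, the last term is at most $\mathcal E/G$ for large $t$. This proves \eqref{eq:radius}.
\end{proof}

\section{The slender jet model with inertia}\label{sec:1d}

For an axisymmetric jet of radius $h(t,z)$ and axial velocity $v(t,z)$, the long-wave approximation of $(\mathbf P)$ with leading order curvature reads, cf.\ \cite{Renardy,Clasen},
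\begin{equation}\label{eq:euler1d}
\begin{aligned}
\partial_t(h^2)+\partial_z(h^2v)&=0,&
\varrho h^2\dtv v&=\partial_z\big(3\eta h^2\partial_zv+\gamma h+Gh^2(B_z-B_r)\big),\\
\dtv B_z&=2B_z\partial_zv-\tfrac1\lambda(B_z-1),\quad&
\dtv B_r&=-B_r\partial_zv-\tfrac1\lambda(B_r-1).
\end{aligned}
\end{equation}
Here $B_z$ and $B_r$ are the axial and radial components of $\B$, and all fields are $L$-periodic. The argument of Section \ref{sec:jet} does not exclude break-up for this model. It gives only a bound on $\int h^{-2}\dd z$, which allows $h$ to vanish at a point. A second estimate is needed.

We assume $\varrho,\eta>0$, normalise $\varrho=1$ and put $\mu=3\eta$. We use the Lagrangian volume coordinate $x\in\mathbb S:=\R/M\Z$, where $\mathrm dx=h^2\mathrm dz$ and $M=\int_0^Lh^2\dd z$. In the variables
\[
w=h^2,\qquad s=1/w,\qquad b=w^2B_z,\qquad c=sB_r ,
\]
system \eqref{eq:euler1d} takes the following form. Subscripts $t$ and $x$ denote derivatives.

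\subsubsection*{Problem $(\mathbf P_{\rm 1D})$:}
Find $v$ and $s,b,c>0$ on $[0,\infty)\times\mathbb S$, with initial values $v_0,s_0,b_0,c_0$, such that
\begin{subequations}\label{P1}
\begin{align}
s_t&=v_x, & v_t&=(\mu w^2v_x+P)_x,\qquad P=\gamma\sqrt w+G(bs-cw^2),\label{P1a}\\
\lambda b_t&=w^2-b, & \lambda c_t&=s-c.\label{P1b}
\end{align}
\end{subequations}

\subsection{Existence of global solutions}

\begin{theorem}[Global existence]\label{thm:1d}
Let $\mu,G,\lambda>0$ and $\gamma\ge0$. Let $v_0,s_0,b_0,c_0\in H^1(\mathbb S)$ with $s_0,b_0,c_0>0$ on $\mathbb S$. Then $(\mathbf P_{\rm 1D})$ has a unique global solution such that, for every $T<\infty$,
\[
v\in C([0,T];H^1)\cap L^2(0,T;H^2)\cap H^1(0,T;L^2),\qquad s,b,c\in H^1(0,T;H^1),
\]
and $s,b,c$ are bounded above and away from zero on $[0,T]\times\mathbb S$. In particular, the radius stays positive for all time.
\end{theorem}

Local existence and uniqueness follow by contraction. Let $\bar v$ belong to a ball of $C([0,\tau];H^1)\cap L^2(0,\tau;H^2)$. We solve $s_t=\bar v_x$ and \eqref{P1b}. In $C([0,\tau];H^1)$, the solutions $s,b,c$ differ from their data by $O(\sqrt\tau)$, and they depend on $\bar v$ with Lipschitz constant $O(\sqrt\tau)$. We then solve the linear parabolic equation for $v$ in \eqref{P1a}. Since $H^1(\mathbb S)$ is an algebra, $\bar v\mapsto v$ is a contraction for small $\tau$. The time $\tau$ depends only on the $H^1$ norms of the data and on $\min s_0$.

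It therefore suffices to bound these quantities for a solution on $[0,T)$ with $T<\infty$. Below, $C$ denotes constants that depend only on $T$, the parameters and the data, and $\|\cdot\|$ is the norm of $L^2(\mathbb S)$.

\subsection{Pointwise bounds}
By \eqref{P1b}, $b\ge b_0e^{-t/\lambda}$ and $c\ge c_0e^{-t/\lambda}$, so $b,c\ge C^{-1}$. With $B_z=bs^2$ and $B_r=cw$, the computation of Lemma \ref{lem:energy} gives
\[
\ddt\int_{\mathbb S}\Big(\frac{v^2}2+2\gamma\sqrt s+\frac G2\big(\varphi(B_z)+2\varphi(B_r)\big)\Big)\dd x+\mu\|wv_x\|^2\le0 .
\]
Using \eqref{eq:phi} and $b\ge C^{-1}$, we obtain
\begin{equation}\label{eq:E1}
\sup_{t<T}\Big(\|v\|^2+\|s\|^2+\int_{\mathbb S}(B_z+B_r)\dd x\Big)+\int_0^T\|wv_x\|^2\dd t\le C,
\qquad\int_{\mathbb S}s\dd x=L .
\end{equation}

\begin{lemma}\label{lem:point}
On $[0,T)\times\mathbb S$ we have $w+b+c\le C$.
\end{lemma}

\begin{proof}
Let $\Psi=\int_0^t(\mu w^2v_x+P)\dd t'$. Then $\Psi_x=v-v_0$, so the oscillation of $\Psi(t,\cdot)$ is bounded by \eqref{eq:E1}. Moreover,
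\[
\ddt\int_{\mathbb S}s\Psi\dd x=\int_{\mathbb S}\big(-v(v-v_0)+\mu wv_x+\gamma\sqrt s+G(B_z-B_r)\big)\dd x ,
\]
and the right-hand side is bounded in $L^1(0,T)$. Since $\int s\dd x=L$, it follows that $|\Psi|\le C$. As $w_t=-w^2v_x$, we have at every $x$
\begin{equation}\label{eq:andrews}
\mu w_t=P-\Psi_t .
\end{equation}

Fix $t<T$, and let $\bar w=w(t_2,x)$ be the maximum of $w$ on $[0,t]\times\mathbb S$. Suppose that $\bar w\ge2\max w(0,\cdot)$ and $\bar w^2\ge\max b_0$. Then $b\le\bar w^2$ up to time $t$, by \eqref{P1b}. Let $t_1<t_2$ be the last time with $w(t_1,x)=\bar w/2$. On $[t_1,t_2]$ we have at $x$
\[
P\le\gamma\sqrt{\bar w}+2G\bar w-C^{-1}\bar w^2 .
\]
If $\bar w$ exceeds a constant $C$, the right-hand side is negative, and then \eqref{eq:andrews} gives $\mu\bar w/2\le2\sup|\Psi|$. Thus $w\le C$, and hence $b\le C$.

Integrating \eqref{eq:andrews} in time now yields $\int_0^ts\dd t'\le C+C\int_0^tc\dd t'$ at every $x$. Since $c\le c_0+\lambda^{-1}\int_0^ts\dd t'$, Gronwall's inequality shows that $c\le C$.
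\end{proof}

\subsection{Gradient bounds and continuation}

\begin{lemma}\label{lem:grad}
For $t<T$ we have $\|w_x\|+\|b_x\|+\|c_x\|\le C$ and $w\ge C^{-1}$.
\end{lemma}

\begin{proof}
The effective velocity $u=v+\mu w_x$ satisfies $u_t=P_x$. We put
\[
Y(t)=1+\|u(t)\|^2+\int_0^t\|sw_x\|^2\dd t' .
\]
By \eqref{eq:E1}, $\|w_x\|^2\le CY$. By \eqref{P1b} and $w\le C$, also $\|b_x\|^2\le CY$.

We test $u_t=P_x$ with $u$. The momentum equation and \eqref{eq:E1} give
\[
\int_0^t\!\!\int_{\mathbb S}vP_x\dd x\dd t'=\tfrac12\|v(t)\|^2-\tfrac12\|v_0\|^2+\mu\int_0^t\|wv_x\|^2\dd t'\le C .
\]
Furthermore, by Young's inequality and Lemma \ref{lem:point},
\begin{align*}
w_xP_x&=\Big(\frac\gamma2\sqrt s-Gbs^2-2Gcw\Big)w_x^2+Gs\,b_xw_x-Gw^2c_xw_x\\
&\le-\frac G2\,bs^2w_x^2+C\big(w_x^2+b_x^2+c_x^2\big).
\end{align*}
Since $b\ge C^{-1}$, we conclude that
\begin{equation}\label{eq:Y}
Y(t)\le C+C\int_0^t\big(Y+\|c_x\|^2\big)\dd t' .
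\end{equation}

Differentiating the equation for $c$ would produce the term $s^2w_x$, which $Y$ does not control. We use instead that the singular part of the elastic force is a time derivative. By \eqref{P1b},
\[
bs-cw^2=\lambda(bc)_t+2c(b-w^2).
\]
Hence $\tilde u=u-G\lambda(bc)_x$ satisfies
\[
\tilde u_t=\big(\gamma\sqrt w+2Gc(b-w^2)\big)_x,\qquad |\tilde u_t|\le C\big(s|w_x|+|b_x|+|c_x|\big),
\]
where we used Lemma \ref{lem:point}, which includes $s\ge C^{-1}$. Since $G\lambda bc_x=u-\tilde u-G\lambda cb_x$, we obtain
\begin{equation}\label{eq:cx}
\|c_x(t)\|^2\le CY(t)+C\int_0^t\big(Y+\|c_x\|^2\big)\dd t' .
\end{equation}
By \eqref{eq:Y}, \eqref{eq:cx} and Gronwall's inequality, $Y+\|c_x\|^2\le C$. This proves the gradient bounds.

Finally, $\int_{\mathbb S}|(\ln w)_x|\dd x\le\|s\|\,\|w_x\|\le C$. At each time there is a point where $s=L/M$. Thus $w\ge C^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1d}]
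By Lemmas \ref{lem:point} and \ref{lem:grad}, the functions $s,w,b,c,P$ are bounded in $L^\infty(0,T;H^1)$, and $s,w,b,c$ are bounded away from zero. We multiply
\[
v_t-\mu w^2v_{xx}=2\mu ww_xv_x+P_x
\]
by $-v_{xx}$ and use $\|v_x\|_{L^\infty}^2\le2\|v_x\|\,\|v_{xx}\|$. This gives
\[
\ddt\|v_x\|^2+C^{-1}\|v_{xx}\|^2\le C\big(1+\|v_x\|^2\big).
\]
So $v$ is bounded in $L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$. The local solution therefore extends beyond every finite $T$.
\end{proof}

\begin{remark}
Simulations often keep the full mean curvature in the one-dimensional momentum equation \cite{Clasen}. Theorem \ref{thm:1d} does not cover that variant. The three-dimensional results of Sections \ref{sec:drop} and \ref{sec:jet} involve no approximation of the curvature.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Andrews} G. Andrews, On the existence of solutions to the equation $u_{tt}=u_{xxt}+\sigma(u_x)_x$, \emph{J. Differential Equations} 35 (1980), 200--231.
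\bibitem{BB} J. W. Barrett and S. Boyaval, Existence and approximation of a (regularized) Oldroyd-B model, \emph{Math. Models Methods Appl. Sci.} 21 (2011), 1783--1837.
\bibitem{BBM} M. Bathory, M. Bul\'i\v{c}ek and J. M\'alek, Large data existence theory for three-dimensional unsteady flows of rate-type viscoelastic fluids with stress diffusion, arXiv:2002.11224.
\bibitem{Bousfield} D. W. Bousfield, R. Keunings, G. Marrucci and M. M. Denn, Nonlinear analysis of the surface tension driven breakup of viscoelastic filaments, \emph{J. Non-Newtonian Fluid Mech.} 21 (1986), 79--97.
\bibitem{BD} D. Bresch and B. Desjardins, Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model, \emph{Comm. Math. Phys.} 238 (2003), 211--223.
\bibitem{BLW} M. Bul\'i\v{c}ek, T. Los and J. Wo\'znicki, On three-dimensional flows of thermo-viscoelastic fluids of Giesekus type, arXiv:2604.27978.
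\bibitem{Clasen} C. Clasen, J. Eggers, M. A. Fontelos, J. Li and G. H. McKinley, The beads-on-string structure of viscoelastic threads, \emph{J. Fluid Mech.} 556 (2006), 283--308.
\bibitem{CDNP} P. Constantin, T. D. Drivas, H. Q. Nguyen and F. Pasqualotto, Compressible fluids and active potentials, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 145--180.
\bibitem{CF} D. C\'ordoba and C. Fefferman, On the collapse of tubes carried by 3D incompressible flows, \emph{Comm. Math. Phys.} 222 (2001), 293--298.
\bibitem{DMS} E. Di Iorio, P. Marcati and S. Spirito, Splash singularities for a general Oldroyd model with finite Weissenberg number, \emph{Arch. Ration. Mech. Anal.} 235 (2020), 1589--1660.
\bibitem{Eggers} J. Eggers, Universal pinching of 3D axisymmetric free-surface flow, \emph{Phys. Rev. Lett.} 71 (1993), 3458--3460.
\bibitem{EHS} J. Eggers, M. A. Herrada and J. H. Snoeijer, Self-similar breakup of polymeric threads as described by the Oldroyd-B model, \emph{J. Fluid Mech.} 887 (2020), A19.
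\bibitem{EntovHinch} V. M. Entov and E. J. Hinch, Effect of a spectrum of relaxation times on the capillary thinning of a filament of elastic liquid, \emph{J. Non-Newtonian Fluid Mech.} 72 (1997), 31--53.
\bibitem{Fontelos} M. A. Fontelos, Break-up and no break-up in a family of models for the evolution of viscoelastic jets, \emph{Z. Angew. Math. Phys.} 54 (2003), 84--111.
\bibitem{GKT} H. Garcke, B. Kov\'acs and D. Trautwein, Viscoelastic Cahn--Hilliard models for tumour growth, arXiv:2204.04147.
\bibitem{Goldin} M. Goldin, J. Yerushalmi, R. Pfeffer and R. Shinnar, Breakup of a laminar capillary jet of a viscoelastic fluid, \emph{J. Fluid Mech.} 38 (1969), 689--711.
\bibitem{GG} V. Gol'dshtein and L. Gurov, Applications of change of variables operators for exact embedding theorems, \emph{Integral Equations Operator Theory} 19 (1994), 1--24.
\bibitem{HL} D. Hu and T. Leli\`evre, New entropy estimates for the Oldroyd-B model and related models, \emph{Commun. Math. Sci.} 5 (2007), 909--916.
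\bibitem{Kanel} Ya. I. Kanel', On a model system of equations of one-dimensional gas motion, \emph{Differ. Uravn.} 4 (1968), 721--734.
\bibitem{KO} R. V. Kohn and F. Otto, Upper bounds on coarsening rates, \emph{Comm. Math. Phys.} 229 (2002), 375--395.
\bibitem{LeMeur} H. Le Meur, Well-posedness of surface wave equations above a viscoelastic fluid, \emph{J. Math. Fluid Mech.} 13 (2011), 481--514.
\bibitem{Lodge} A. S. Lodge, \emph{Elastic Liquids}, Academic Press, 1964.
\bibitem{MP} J. M\'alek and V. Pr\r{u}\v{s}a, Derivation of equations for continuum mechanics and thermodynamics of fluids, in \emph{Handbook of Mathematical Analysis in Mechanics of Viscous Fluids}, Springer, 2018, 3--72.
\bibitem{OP} G. I. Ogilvie and M. R. E. Proctor, On the relation between viscoelastic and magnetohydrodynamic flows and their instabilities, \emph{J. Fluid Mech.} 476 (2003), 389--409.
\bibitem{Renardy} M. Renardy, Some comments on the surface-tension driven break-up (or the lack of it) of viscoelastic jets, \emph{J. Non-Newtonian Fluid Mech.} 51 (1994), 97--107.
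\end{thebibliography}

\end{document}
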